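\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{theom}{Theorem}
\renewcommand{\thetheom}{\Alph{theom}}
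\theoremstyle{definition}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title[Degrees and volumes of Severi varieties]{Degrees and volumes of Severi varieties of line bundles over a curve of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a line bundle over a smooth projective curve of genus $h$. The compact curves of given degree and geometric genus in its total space form a weighted cone. We compute the degrees of all these cones when $\deg L>\max(0,2h-2)$, and when $h\geqslant 2$ and $L$ is the canonical bundle. The formula is a sum over the eigenvectors of the quantum KdV hierarchy. In the canonical case the cones are the equigeneric strata of the Hitchin base. We prove that their degrees give their special K\"ahler volumes, and the asymptotic number of spectral curves with integral periods. Over an elliptic curve, the generating series of the degrees are quasi-modular for every line bundle of positive degree.
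\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

We study the Severi varieties of the total space of a line bundle $L$ over a smooth connected complex projective curve $B$, with no restriction on the genus of $B$ or on the number of nodes.

\medskip

\textbf{Curves in a line bundle.} When $B$ is elliptic, T.~Blomme \cite{Bl} counts the curves through general points by means of floor diagrams, extending work of J.~B\"ohm, C.~Goldner and H.~Markwig \cite{BGM}. He expresses these counts in a Fock space, and proves that their generating series are quasi-modular when $\deg L=0$. The method rests on a degeneration of the surface to a union of toric surfaces. This degeneration has no direct analogue over a base of higher genus.

\medskip

\textbf{Strata of the Hitchin base.} In higher genus the main example is $L=K_B$. The surface is then the cotangent bundle of $B$. Its compact curves are the spectral curves of Higgs bundles, and their parameter space is the Hitchin base \cite{Hi87}. The Severi varieties are the loci over which the abelian part of the Hitchin fiber has a given dimension. In codimension one they are part of the Hitchin discriminant, whose class was computed by D.~Korotkin and P.~Zograf \cite{KZ} and by M.~Basok \cite{Ba}. In rank two their degrees follow from the formula of de Jonqui\`eres. We know of no earlier formula for arbitrary rank and codimension.

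\medskip

\textbf{Degrees and volumes.} N.~Hitchin showed that strata of nodal spectral curves are the bases of smaller integrable systems, and so carry special K\"ahler metrics \cite{Hi19,Hi21}. The volume form is the Lebesgue measure in period coordinates. This suggests a comparison with the strata of abelian differentials, whose volumes were computed by A.~Eskin and A.~Okounkov \cite{EO}. The difference is that here the base curve is fixed. For the open stratum in rank two, the volume is essentially the Hubbard--Masur function, which is independent of $B$ by a theorem of M.~Mirzakhani \cite{Dum}.

\medskip

\textbf{Local curves and Fock space.} Fock spaces were brought to the Severi problem by Y.~Cooper and R.~Pandharipande \cite{CP}. We use the one which appears in the local Gromov--Witten theory of curves of J.~Bryan and R.~Pandharipande \cite{BP1,BP2}. The relevant operators are the quantum KdV Hamiltonians of A.~Buryak and P.~Rossi \cite{BR}. Their eigenvectors were found by B.~Dubrovin \cite{Du} in the dispersionless case, and constructed in general by G.~Ruzza and D.~Yang \cite{RY}.

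\subsection{Results}

\textbf{Complex setting.} Let $h$ be the genus of $B$ and $k$ the degree of $L$. We consider two cases:
\begin{itemize}
\item[(P)] $k>\max(0,2h-2)$;
\item[(K)] $h\geqslant 2$ and $L=K_B$.
\end{itemize}
The compact curves of degree $n$ over $B$ in the total space $S$ of $L$ are parametrized by
$$A_n=\bigoplus_{i=1}^n H^0(B,L^i).$$
Let $V_{n,g}\subset A_n$ be the closure of the set of integral curves of geometric genus $g$. It is stable under the action of $\CC^*$ which scales the fibers of $L$. This action has weight $i$ on $H^0(B,L^i)$, so the coordinate ring of $V_{n,g}$ is graded. The \emph{degree} of $V_{n,g}$ is the rational number
$$e_{n,g}=\lim_{x\to 1}\,(1-x)^{\dim V_{n,g}}\sum_{m\geqslant 0}\dim\CC[V_{n,g}]_m\,x^m.$$
We set $e_{n,g}=0$ if $V_{n,g}$ is empty. This is the degree of the Severi variety in the weighted projective space $\PP(A_n)$. We collect these numbers in the polynomial
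$$e_n(u)=\sum_g e_{n,g}\,u^{2g-2-n(2h-2)}.$$

\medskip

\textbf{Formula for the degrees.} The quantum KdV hierarchy is a family of commuting operators on $\CC[[u]][p_1,p_2,\dots]$. The first non-trivial one is
\begin{equation}\label{eq:H1}
H_1=\frac12\sum_{i,j\geqslant 1}\left((i+j)p_ip_j\frac{\partial}{\partial p_{i+j}}+ij\,p_{i+j}\frac{\partial^2}{\partial p_i\partial p_j}\right)-\frac{u}{12}\sum_{i\geqslant 1} i^3p_i\frac{\partial}{\partial p_i},
\end{equation}
and the others follow from it by an explicit recursion \cite{BR}. Their common eigenvectors $r_\lambda(p_1,p_2,\dots)$ are indexed by partitions and reduce to the Schur functions at $u=0$. Using the Hall scalar product, put
\begin{equation}\label{eq:Z}
Z_n=\sum_{\lambda\vdash n}\frac{\langle r_\lambda,r_\lambda\rangle^{h-1}\; r_\lambda(1,0,0,\dots)^{k+2-2h}}{r_\lambda\big(1,-\tfrac u2,\tfrac{u^2}{3},-\tfrac{u^3}{4},\dots\big)^{k}},
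\qquad F=\log\Big(1+\sum_{n\geqslant 1}Z_nq^n\Big).
\end{equation}
These series do not depend on the normalization of the $r_\lambda$.

\begin{theom}\label{theo:A}
Let $n\geqslant 1$. In case \textup{(P)} we have $e_n(u)=[q^n]F$. In case \textup{(K)} we have
$$e_n(u)=-\frac{1}{(2h-2)n^2u^2}\,[q^n]\exp\Big(-(2h-2)\,n\,u^2\,q\frac{\partial F}{\partial q}\Big).$$
In particular, in each case the degrees depend only on $h$ and $k$.
\end{theom}

Neither $B$ nor $L$ is assumed to be general. At $u=0$, formula \eqref{eq:Z} is the Frobenius--Mednykh count $\sum_\lambda(n!/\dim\lambda)^{2h-2}$ of the unramified covers of $B$.

\medskip

\textbf{Volumes and integral periods.} In case (K), let $\eta$ be the tautological $1$-form of $S=T^*B$. The \emph{area} of a spectral curve $C$ is $\frac i2\int_C\eta\wedge\overline\eta$. We say that an integral curve $C$ has \emph{integral periods} if $\re\int_\gamma\eta\in\ZZ$ for every loop $\gamma$ on its normalization.

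\begin{theom}\label{theo:B}
In case \textup{(K)}, the special K\"ahler volume of the part of $V_{n,g}$ with area at most $1$ is $\pi^ge_{n,g}/g!$. As $X\to\infty$, the number of integral spectral curves of degree $n$ and geometric genus $g$, with integral periods and area at most $X$, is
$$\frac{\pi^g}{g!}\,e_{n,g}\,X^g+O(X^{g-1/2}).$$
\end{theom}

Together with Theorem \ref{theo:A}, this gives the volume of every equigeneric stratum of integral curves in the Hitchin base of $\mathrm{GL}_n$.

\medskip

\textbf{Quasi-modularity.} Over an elliptic curve we obtain the following statement for the bundles of positive degree, which the quasi-modularity theorem of \cite{Bl} does not concern.

\begin{theom}\label{theo:C}
If $h=1$, $k\geqslant 1$ and $g\geqslant 2$, then $\sum_{n\geqslant 1}e_{n,g}q^n$ is a quasi-modular form for $\mathrm{SL}_2(\ZZ)$, up to an additive constant.
\end{theom}

\medskip

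\textbf{Correspondence theorem.} The main step towards Theorem \ref{theo:A} is Theorem \ref{theo:corr}, which relates $e_{n,g}$ to an integral over the space of stable maps to $B$. Reading the degree of a weighted cone from such an integral is an idea from the ELSV formula \cite{ELSV}. Reduced virtual classes are used to count curves on surfaces in \cite{BL,KT}. In case (K) the reducible curves also contribute, and we show that their contributions are given by Cayley's count of trees. We then evaluate the integrals with the gluing formulas of \cite{BP2}.

\subsection{Further directions}

\textbf{Point conditions.} The invariants of \cite{Bl} count curves through general points. Point conditions are not homogeneous for the action of $\CC^*$, so these counts differ from the degrees $e_{n,g}$. We do not compute them for $h\geqslant 2$.

\textbf{Other groups.} Cameral covers give Severi varieties in the Hitchin base of any reductive group. It would be interesting to find the operator which replaces \eqref{eq:H1} for them.

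\subsection{Plan of the paper}

\begin{itemize}[label=-]
\item Section \ref{sec:setting} gives the dimension of the Severi varieties and the basic properties of their degrees.
\item Section \ref{sec:volumes} treats the counting problem and proves Theorem \ref{theo:B}.
\item Section \ref{sec:corr} proves the correspondence theorem.
\item Section \ref{sec:fock} contains the Fock space computation and proves Theorem \ref{theo:A}.
\item Section \ref{sec:examples} gives examples and proves Theorem \ref{theo:C}.
\end{itemize}

\medskip

\textit{Notations.} We write $\kappa=2h-2$ and $c=k-\kappa$. Thus $c\geqslant 1$ in case (P) and $c=0$ in case (K). The coefficient of $q^n$ is denoted by $[q^n]$. A partition $\mu$ has length $\ell(\mu)$, and $z_\mu=|\Aut\mu|\prod_i\mu_i$. We put $p_\mu=\prod_ip_{\mu_i}$ and $\langle p_\mu,p_\nu\rangle=z_\mu\delta_{\mu\nu}$. Chow groups have rational coefficients.

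\section{Complex setting}\label{sec:setting}

\subsection{Spectral curves}

A point $a=(a_1,\dots,a_n)$ of $A_n$ defines the curve $C_a\subset S$ with equation
$$P_a=y^n+a_1y^{n-1}+\dots+a_n=0,$$
where $y$ is the tautological section of the pull-back of $L$. Conversely, a family of compact divisors of degree $n$ over $B$ is cut out by the characteristic polynomial of $y$. So $A_n$ is the scheme of such divisors. Adding divisors defines finite $\CC^*$-equivariant maps $A_{n_1}\times\dots\times A_{n_r}\to A_{n_1+\dots+n_r}$.

The bundle $K_S$ is the pull-back of $K_B\otimes L^{-1}$, so $-K_S\cdot C_a=nc$. By adjunction, $C_a$ has arithmetic genus $g_{\max}=1+n(h-1)+kn(n-1)/2$. Set
$$d(n,g)=\begin{cases}g-1+nc&\text{in case (P),}\\ g&\text{in case (K).}\end{cases}$$
The Riemann--Roch theorem gives $\dim A_n=d(n,g_{\max})$.

\subsection{Dimension of the Severi varieties}

The arguments of this subsection are classical, see \cite{AC,DH}. Let $W_{n,g}\subset A_n$ be the constructible set of integral curves of geometric genus $g$. Call a smooth connected locally closed subvariety $U\subset W_{n,g}$ \emph{good} if the normalizations $f_a:\Sigma_a\to S$ of its curves form a smooth proper family. By generic smoothness and Noetherian induction, $W_{n,g}$ is a finite disjoint union of good subvarieties.

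A tangent vector $v\in T_aU$ gives a section of the normal sheaf of $f_a$. Its exterior product with $df_a$ is a section
$$\theta_v\in H^0(\Sigma_a,K_{\Sigma_a}\otimes f_a^*K_S^{-1}),$$
which vanishes at the critical points of $f_a$.

\begin{lem}\label{lem:inj}
The map $v\mapsto\theta_v$ is injective.
\end{lem}

\begin{proof}
Near a general point, $C_a$ is a graph $y=y(x)$. In these coordinates $\theta_v$ is the variation $\dot y=-\dot P/\partial_yP_a$. If $v\neq 0$, then $\dot P$ is non-zero and has degree less than $n$ in $y$. It therefore does not vanish identically on the integral curve $C_a$.
\end{proof}

\begin{prop}\label{prop:dim}
Every irreducible component of $V_{n,g}$ has dimension $d(n,g)$, and $f_a$ is an immersion at its general point $a$.
\end{prop}

\begin{proof}
In the versal deformation of a plane curve singularity, the $\delta$-constant stratum has codimension $\delta$ \cite{DH}. So $W_{n,g}$ has codimension at most $g_{\max}-g$ in $A_n$ at each of its points, and its components have dimension at least $d(n,g)$.

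The line bundle $K_{\Sigma_a}\otimes f_a^*K_S^{-1}$ has degree $2g-2+nc$, and it is the canonical bundle in case (K). In both cases its space of sections has dimension $d(n,g)$. Lemma \ref{lem:inj} gives the upper bound on the dimension. It also shows that every section is some $\theta_v$ when $a$ is general. If $n\geqslant 2$, this line bundle has no base point, so $f_a$ has no critical point. If $n=1$, the curves are sections of $L$.
\end{proof}

\subsection{Degrees of weighted cones}

Let $T=\CC^*$ act on a vector space $A$ with positive weights $w_1,\dots,w_N$. Let $V\subset A$ be closed, invariant and of pure dimension $d$. Define its degree $e(V)$ from its Hilbert series, as in the introduction. We have $e(A)=1/\prod w_j$ and $e(V\times V')=e(V)e(V')$.

Let $\CC_1$ be the representation of weight one, and $t$ its equivariant first Chern class. The degree is the equivariant multiplicity at the origin \cite[Section 4]{Br}:
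\begin{equation}\label{eq:mult}
[V]=e(V)\,t^{-d}\,[0]\quad\text{in }A^T_*(A)[t^{-1}].
\end{equation}

\section{Enumerative problem and volumes}\label{sec:volumes}

In this section we are in case (K).

\begin{prob}
How many integral spectral curves of degree $n$ and geometric genus $g$ have integral periods and area at most $X$?
\end{prob}

\subsection{Period coordinates}

Let $U\subset W_{n,g}$ be good. Locally on $U$, the Gauss--Manin connection identifies the groups $H^1(\Sigma_a,\RR)$ with $\RR^{2g}$, and their integral lattices with $\ZZ^{2g}$. This defines a map
$$\Per:a\longmapsto[\re f_a^*\eta]\in\RR^{2g}.$$
The next lemma is the usual description of the special K\"ahler structure, compare \cite{Hi21}.

\begin{lem}\label{lem:periods}
The map $\Per$ is an immersion. If $\dim U=g$, it pulls the Lebesgue measure back to $\omega^g/g!$, where $\omega=\frac i2\partial\overline\partial\area$.
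\end{lem}

\begin{proof}
Trivialize $K_S$ by $d\eta$. By Cartan's formula, the derivative of $[f_a^*\eta]$ along $v$ is the class of the holomorphic form $\theta_v$. A non-zero holomorphic form has a non-zero real class, so $\Per$ is an immersion by Lemma \ref{lem:inj}.

Assume $\dim U=g$, and let $\alpha_j,\beta_j$ be the periods of $f_a^*\eta$ on a symplectic basis. The $\alpha_j$ are local coordinates, and $d\beta=\tau\,d\alpha$, where $\tau$ is the period matrix of $\Sigma_a$. The bilinear relations give $\area=\im\sum\overline{\alpha_j}\beta_j$. Since $\tau$ is symmetric,
$$\omega=\frac i2\sum_{j,l}\im\tau_{jl}\,d\alpha_j\wedge d\overline{\alpha_l}=\sum_j d\re\beta_j\wedge d\re\alpha_j.\qedhere$$
\end{proof}

The form $\omega$ is the special K\"ahler form. We let $\Vol_{n,g}$ be the integral of $\omega^g/g!$ over the locus $\area<1$ in the good subvarieties of dimension $g$ of a decomposition of $W_{n,g}$. By scaling, the locus $\area=1$ has measure zero.

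\subsection{The volume as a Lelong number}

\begin{prop}\label{prop:vol}
We have $\Vol_{n,g}=\pi^ge_{n,g}/g!$.
\end{prop}

\begin{proof}
The area is defined on all of $A_n$ by the formula $\int_B\sum_j\frac i2y_j\wedge\overline{y_j}$, where the local $1$-forms $y_j$ are the roots of $P_a$. The sum of the squared moduli of the roots of a monic polynomial is a continuous plurisubharmonic function of its coefficients. So the area is continuous and plurisubharmonic. It is positive away from $0$, and $\area(\zeta\cdot a)=|\zeta|^2\area(a)$ for $\zeta\in T$.

We first pass to equal weights. Choose homogeneous linear coordinates on $A_n$, of weights $w_1,\dots,w_N$. Let $\rho:\CC^N\to A_n$ send $(x_j)$ to $(x_j^{w_j})$. This map is finite and flat of degree $D=\prod w_j$. The Hilbert series of $\rho^{-1}(V_{n,g})$ is that of $V_{n,g}$ multiplied by $\prod_j(1-x^{w_j})/(1-x)$. Hence the cycle $\Gamma=\rho^*V_{n,g}$ is an ordinary cone of degree $De_{n,g}$.

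The function $\varphi=\area\circ\rho$ is continuous, plurisubharmonic and homogeneous of degree two, so it is comparable to $\|x\|^2$. For every linear form $l$, the function $|e^{l(x)}|^2\varphi(x)=\varphi(e^{l(x)}x)$ is plurisubharmonic. Therefore $\psi=\frac12\log\varphi$ is plurisubharmonic. By \cite[III, 5.5]{De}, the generalized Lelong number of $\Gamma$ with respect to $\psi$ is
$$\nu(\Gamma,\psi)=\lim_{\epsilon\to0}\epsilon^{-g}\int_{\varphi<\epsilon}[\Gamma]\wedge\Big(\frac{i}{2\pi}\partial\overline\partial\varphi\Big)^g .$$
By homogeneity, the expression under the limit does not depend on $\epsilon$.

The difference $\psi-\log\|x\|$ is bounded. By Demailly's comparison theorem \cite[III, 7.1]{De}, $\nu(\Gamma,\psi)$ is the ordinary Lelong number of $\Gamma$ at $0$. By Thie's theorem \cite[III, 7.7]{De}, this is the degree of the cone. Thus
$$\int_{\varphi<1}[\Gamma]\wedge\Big(\frac i2\partial\overline\partial\varphi\Big)^g=\pi^gD\,e_{n,g}.$$
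Since $\varphi$ is locally bounded, this Monge--Amp\`ere measure gives no mass to proper analytic subsets of the components of $\Gamma$, as one sees on a resolution. We can therefore compute the integral above the good subvarieties of dimension $g$. As $\rho_*\Gamma=D\,V_{n,g}$, it equals $D\,g!\Vol_{n,g}$.
\end{proof}

\subsection{Counting the curves}

\begin{proof}[Proof of Theorem \ref{theo:B}]
The first statement is Proposition \ref{prop:vol}. For the second, we rescale by $X^{-1/2}\in T$. We must then count the points $a\in W_{n,g}$ with $\area(a)\leqslant 1$ and $\Per(a)\in X^{-1/2}\ZZ^{2g}$.

Decompose $W_{n,g}$ into good subvarieties. By Hardt's theorem \cite{vdD}, each of them is a finite disjoint union of semialgebraic pieces over which the family $\Sigma_a$ is semialgebraically trivial. On each piece, choose semialgebraic loops forming a basis of the first integral homology of one fiber, and transport them by the trivialization. This makes $\Per$ single-valued on the piece.

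The periods and the area are integrals of semialgebraic functions depending on parameters. By \cite{CLR}, they are definable in the o-minimal structure $\RR_{\mathrm{an,exp}}$. The curves of area at most $1$ lie in a compact subset of $S$. A semialgebraic family of loops in a compact set has bounded length, because each coordinate has a bounded number of intervals of monotonicity. So $\Per$ is bounded on $\{\area\leqslant 1\}$.

By Lemma \ref{lem:periods}, the fibers of $\Per$ are discrete. Being definable, they are uniformly finite. After a further finite definable subdivision, we may assume that $\Per$ is injective on each piece \cite{vdD}. The parts of the pieces with area at most $1$ then have bounded definable images $Y_1,\dots,Y_m\subset\RR^{2g}$. The good subvarieties of dimension less than $g$ give sets of measure zero. By Lemma \ref{lem:periods}, the measures of the $Y_j$ therefore add up to $\Vol_{n,g}$.

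Finally, Davenport's estimate for bounded definable sets \cite{BW} gives
$$\#\big(Y_j\cap X^{-1/2}\ZZ^{2g}\big)=\operatorname{vol}(Y_j)X^g+O(X^{g-1/2}).$$
Summing over $j$ finishes the proof.
\end{proof}

\section{Correspondence theorem}\label{sec:corr}

\subsection{Statement}

Let $\Mbar_g(B,n)$ be the space of connected stable maps of genus $g$ and degree $n$. Denote its universal curve by $\pi$ and its universal map by $f$. Its virtual dimension is $b=2g-2-n\kappa$. Put
$$I_{n,g}=\int_{[\Mbar_g(B,n)]^\vir}c_b(-R\pi_*f^*L).$$

\begin{theo}\label{theo:corr}
In case \textup{(P)} we have $I_{n,g}=e_{n,g}$. In case \textup{(K)} we have
\begin{equation}\label{eq:trees}
I_{n,g}=\sum_{r\geqslant 1}\frac{\kappa^{r-1}n^{r-2}}{r!}\sum_{\substack{n_1+\dots+n_r=n\\ g_1+\dots+g_r=g}}\ \prod_{i=1}^r n_i\,e_{n_i,g_i}.
\end{equation}
\end{theo}

We prove this by computing one equivariant class on $A_n$ in two ways. Let $M=\Mbar_g(S,n)$ be the space of connected stable maps to $S$ of degree $n$ over $B$. Taking the image cycle defines a $T$-equivariant morphism $\chi:M\to A_n$, by the divisor construction of \cite{FP}. It is proper, being the base change to $A_n$ of the corresponding morphism for the projective surface $\PP(L\oplus\OO)$.

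The fixed locus of $M$ is $\Mbar_g(B,n)$. Its virtual normal bundle is $R\pi_*f^*L\otimes\CC_1$, of rank $nk+1-g$. Virtual localization \cite{GP} gives
\begin{equation}\label{eq:loc}
\chi_*[M]^\vir=I_{n,g}\,t^{-(g-1+nc)}\,[0].
\end{equation}

For the second computation we work on $Y=\chi(M)$. If $\dim Y\leqslant d$, then $A_d^T(Y)$ is freely generated by the irreducible components of dimension $d$. So a class in this group is determined over their general points.

\subsection{Line bundles of large degree}

\begin{proof}[Proof of Theorem \ref{theo:corr} in case \textup{(P)}]
Let $\sum_{i=1}^r m_iC_i$ be the image cycle of a map in $M$, where $C_i$ is integral of degree $n_i$ and geometric genus $g_i$. Each $C_i$ is dominated by a component of the domain, so $\sum g_i\leqslant g$. By Proposition \ref{prop:dim}, the cycles of this type form a set of dimension at most
$$\sum_i(g_i-1+n_ic)\leqslant g-1+nc.$$
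Since $c\geqslant 1$, equality requires $r=1$, $m_1=1$ and $g_1=g$. So $\dim Y\leqslant d(n,g)$, and the components of $Y$ of this dimension are those of $V_{n,g}$.

Over a general point of such a component, the only stable map is the normalization. Indeed, any other components of the domain would form contracted rational trees, which are unstable. The normalization has no automorphisms and is an immersion. Its normal bundle has degree $2g-2+nc>2g-2$, so it is unobstructed. Hence $\chi_*[M]^\vir=[V_{n,g}]$. We conclude by comparing \eqref{eq:mult} with \eqref{eq:loc}.
\end{proof}

\subsection{The canonical bundle}

We now assume (K). The virtual dimension of $M$ is $g-1$, whereas the Severi varieties have dimension $g$.

The form $d\eta$ identifies $T_S$ with $\Omega_S\otimes\CC_1$. For a stable map $f:\Sigma\to S$, it induces a non-zero map $f^*T_S\to\omega_\Sigma\otimes\CC_1$, which is surjective on $H^1$ by Serre duality. This gives a surjective equivariant cosection $\mathrm{Ob}_M\to\OO_M\otimes\CC_1$ of the obstruction sheaf \cite[Section 6]{KL}.

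Choose an equivariant global resolution $E_0\to E_1$ of the dual obstruction complex. Let $E_1'$ be the kernel of the induced surjection $E_1\to\OO_M\otimes\CC_1$. By \cite[Section 4]{KL}, the cone in $E_1$ which defines the virtual class is supported in $E_1'$. Intersecting it with the zero section of $E_1'$ defines the reduced class $[M]^\red\in A_g^T(M)$, and
\begin{equation}\label{eq:red}
[M]^\vir=t\,[M]^\red.
\end{equation}

\begin{lem}\label{lem:transverse}
For $1\leqslant i\leqslant r$, let $V_i$ be a component of $V_{n_i,g_i}$. Let $(C_1,\dots,C_r)$ be general in $\prod V_i$. Then for $i\neq j$ the curves $C_i$ and $C_j$ meet transversally, in $\kappa n_in_j$ points which are smooth on both. No three of the curves have a common point.
\end{lem}

\begin{proof}
The conditions are open, so one example is enough. The connected group $H^0(B,K_B)$ acts on $S$ by translation and preserves each $V_i$. Start with integral curves $C_i\in V_i$, and translate them one after another.

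Suppose that $C_1,\dots,C_{j-1}$ have been placed. Let $\Delta\subset B$ be a finite set containing the branch points of all the normalizations $\Sigma_i\to B$, the images of the singular points of all the $C_i$, and the images of the intersection points obtained so far. For $i<j$, the difference $y_i-y_j$ is a section of the pull-back of $K_B$ to the reduced curve $\Sigma_i\times_B\Sigma_j$.

Since $K_B$ has no base point, Bertini's theorem applies. For general $\alpha\in H^0(B,K_B)$, the section $y_i-y_j-\alpha$ has only simple zeros, and none of them lies over $\Delta$. There are $\kappa n_in_j$ of these zeros, and they correspond to the points of $C_i\cap(C_j+\alpha)$. We replace $C_j$ by $C_j+\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:corr} in case \textup{(K)}]
Consider again a map $f:\Sigma\to S$ in $M$ with image cycle $\sum m_iC_i$. The cycles of this type form a set of dimension at most $\sum g_i\leqslant g$. In particular $\dim Y\leqslant g$.

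Suppose that $\sum g_i=g$. We have $g_i\geqslant h\geqslant 2$, so a cover of degree at least two of the normalization $\Sigma_i$ has genus greater than $g_i$. Hence every $m_i$ equals $1$. Moreover the dual graph of $\Sigma$ is a tree, its non-contracted components are the $\Sigma_i$, and its other components are rational. The components of $Y$ of dimension $g$ are therefore the images $Y'$ of the products $V_1\times\dots\times V_r$ of Lemma \ref{lem:transverse}, with $\sum n_i=n$ and $\sum g_i=g$.

\smallskip

We count the stable maps over a general point of $Y'$. A maximal connected contracted subcurve of $\Sigma$ would be rational, and so would meet the rest of $\Sigma$ in at least three points. As the dual graph is a tree, three different $C_i$ would have a common point. This is excluded by Lemma \ref{lem:transverse}.

So $\Sigma$ is obtained by gluing the $\Sigma_i$ above $r-1$ of the intersection points. The choices correspond to the spanning trees of the graph with $r$ vertices and $\kappa n_in_j$ edges between $i$ and $j$. By the weighted form of Cayley's formula, their number is
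$$\mathcal{T}(n_1,\dots,n_r)=\kappa^{r-1}n^{r-2}\,n_1\cdots n_r.$$

\smallskip

Next we show that each of these maps has multiplicity one. It has no automorphisms and is locally an embedding, including at the nodes. By adjunction its normal bundle is $\omega_\Sigma$. The tangent space of $M$ at $f$ is thus $H^0(\omega_\Sigma)$, of dimension $g$. The chosen intersection points persist when the $C_i$ move in the $V_i$, so $M$ has dimension at least $g$ at $f$. Hence $M$ is smooth of dimension $g$ at $f$. The obstruction space is $H^1(\omega_\Sigma)$, of dimension one, and the cosection is an isomorphism on it. Near $f$, the reduced class is therefore the fundamental class.

\smallskip

It follows that $[Y']$ has coefficient $\mathcal{T}(n_1,\dots,n_r)$ in $\chi_*[M]^\red$. The $r$ components of a general curve of $Y'$ can be ordered in $r!$ ways. Writing $\sigma$ for the addition of divisors, we obtain
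$$\chi_*[M]^\red=\sum_{r\geqslant 1}\frac1{r!}\sum_{\substack{\sum n_i=n\\ \sum g_i=g}}\mathcal{T}(n_1,\dots,n_r)\;\sigma_*[V_{n_1,g_1}\times\dots\times V_{n_r,g_r}].$$
Apply \eqref{eq:mult} on $\prod A_{n_i}$ and use $\sigma_*[0]=[0]$. The last class is then $t^{-g}\prod e_{n_i,g_i}\,[0]$. Together with \eqref{eq:loc} and \eqref{eq:red}, this gives \eqref{eq:trees}.
\end{proof}

Relation \eqref{eq:trees} can be inverted in closed form.

\begin{coro}\label{coro:inv}
Let $\mathcal{I}=\sum_{n\geqslant1,\,g}I_{n,g}\,u^{2g-2-n\kappa}q^n$. In case \textup{(K)},
$$e_n(u)=-\frac{1}{\kappa n^2u^2}[q^n]\exp\Big(-\kappa nu^2\,q\frac{\partial\mathcal{I}}{\partial q}\Big).$$
\end{coro}

\begin{proof}
Put $\Phi(q)=\kappa u^2\sum_n ne_n(u)q^n$ and $R(q)=\kappa u^2q\,\partial\mathcal{I}/\partial q$. In a term of \eqref{eq:trees} we have
$$2g-2-n\kappa=2(r-1)+\sum_i(2g_i-2-n_i\kappa).$$
So \eqref{eq:trees} says that $[q^n]R=\frac1n[q^n]e^{n\Phi}$ for all $n\geqslant1$. By Lagrange inversion, this means that $R(q)=\Phi(w)$, where $w=qe^{\Phi(w)}$. Then $q=we^{-R(q)}$. Applying Lagrange inversion in the other direction gives $-[q^n]\Phi=\frac1n[q^n]e^{-nR}$.
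\end{proof}

\section{The Fock space approach}\label{sec:fock}

It remains to prove that $\mathcal{I}=F$. In this section $h\geqslant 0$ and $k\in\ZZ$ are arbitrary.

\subsection{The quantum KdV hierarchy}

Give $p_i$ degree $i$, and let $\F_n$ be the part of degree $n$ of $\CC[[u]][p_1,p_2,\dots]$. The adjoint of multiplication by $p_i$ is $p_i^\perp=i\,\partial/\partial p_i$. Write $c_u=\sum_iu^ic_i$ for the Chern polynomial, $\EE$ for the Hodge bundle, and $\mathrm{DR}_g$ for the double ramification cycle. For $j\geqslant 0$, set
\begin{equation}\label{eq:Hj}
H_j=\sum_{g\geqslant 0}\ \sum_{|\mu|=|\nu|>0}\frac{1}{|\Aut\mu|\,|\Aut\nu|}\left(\int_{\mathrm{DR}_g(0,\mu,-\nu)}\psi_1^j\,c_u(\EE^\vee)\right)p_\mu\,p_\nu^\perp .
\end{equation}
Up to additive constants, these are the Hamiltonians of \cite{BR}, with $\hbar=1$, $U_0=0$ and $\epsilon^2=u$ in the notation of \cite{RY}. For $j=1$ one finds \eqref{eq:H1}. We use the following result.

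\begin{prop}[\cite{Du}, {\cite[Proposition 1.2]{RY}}]\label{prop:RY}
The module $\F_n$ has a basis $(r_\lambda)_{\lambda\vdash n}$ of common eigenvectors of the $H_j$, with $r_\lambda$ congruent to the Schur function $s_\lambda$ modulo $u$. Different partitions have different sequences of eigenvalues, already at $u=0$.
\end{prop}

\subsection{Gluing formulas}

Fix $r$ points of $B$ and partitions $\mu^1,\dots,\mu^r$ of $n$. Let $\Mbar^\bullet(B,\mu^1,\dots,\mu^r)$ be the space of relative stable maps of all genera with these ramification profiles. As in \cite{BP2}, the domain may be disconnected, no connected component is contracted, and the relative points of the domain are not labeled. Define a multilinear form $Z(h|k)$ on $\F_n$ by
$$Z(h|k)\Big(\frac{p_{\mu^1}}{z_{\mu^1}},\dots,\frac{p_{\mu^r}}{z_{\mu^r}}\Big)=\int_{[\Mbar^\bullet(B,\mu^1,\dots,\mu^r)]^\vir}c_u(-R\pi_*f^*L).$$
It is symmetric and depends only on $h$ and $k$, by deformation invariance. For $r=0$ it is the series $[q^n]\exp\mathcal{I}$.

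These forms satisfy the gluing formulas of \cite[Theorem 3.2]{BP2}. Contracting an argument of $Z(h'|k')$ with an argument of $Z(h''|k'')$ by the Hall product gives $Z(h'+h''|k'+k'')$. Contracting two arguments of $Z(h|k)$ gives $Z(h+1|k)$. The reference treats a sum of two line bundles, and its proof applies unchanged to one. It combines J.~Li's degeneration formula \cite{Li} with the normalization sequence of the domain. The nodes contribute a trivial bundle to that sequence, which does not affect $c_u$.

\begin{lem}\label{lem:caps}
For $v,w\in\F_n$ we have
$$Z(0|0)(v)=v(1,0,0,\dots),\quad Z(0|0)(v,w)=\langle v,w\rangle,\quad Z(0|-1)(v)=v\big(1,-\tfrac u2,\tfrac{u^2}3,\dots\big).$$
\end{lem}

\begin{proof}
It is enough to find the connected contributions, of genus $g$ and degree $m$. If $L$ is trivial, the integrand is $c_u(\EE^\vee)$. It vanishes in degrees above $g$.

With one profile $\mu$, the virtual dimension is $2g-2+m+\ell(\mu)$. It is at most $g$ only if $g=0$ and $m=1$. This case contributes $1$.

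With two profiles, the virtual dimension is $2g-2+\ell(\mu)+\ell(\nu)$. It is at most $g$ only if $g=0$ and $\mu=\nu=(m)$. The cover $x\mapsto x^m$ contributes $1/m$.

For $L=\OO(-1)$, the class $-R\pi_*f^*L$ is a vector bundle of rank $g-1+m$. This rank is at least $2g-2+m+\ell(\mu)$ only if $g=0$ and $\mu=(m)$. The integral of the top Chern class is then $(-1)^{m-1}/m^2$, see \cite[Theorem 5.1]{BP1} and \cite[Proposition 5.2]{GPS}. So this case contributes $(-u)^{m-1}/m^2$.

Taking disjoint unions gives the three formulas.
\end{proof}

Define a product on $\F_n$ by $\langle v*w,x\rangle=Z(0|0)(v,w,x)$. By the gluing formulas and Lemma \ref{lem:caps}, it makes $\F_n$ a commutative Frobenius algebra. Its pairing is the Hall product and its unit is $\one=p_1^n/n!$.

At $u=0$, the next statement is the familiar description of stationary descendants \cite{OP1,Ro}.

\begin{prop}\label{prop:Hmult}
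Each $H_j$ acts on $\F_n$ as the product by an element $x_j\in\F_n$.
\end{prop}

\begin{proof}
Define forms $Z^j$ in the same way as $Z(0|0)$, but with one marked point carrying the insertion $\psi_1^j\,\mathrm{ev}_1^*[\mathrm{pt}]$. Let $x_j$ be defined by $Z^j(v)=\langle x_j,v\rangle$. Degenerate $\PP^1$ into two components, one carrying two relative points and the other the point class. The degeneration formula gives $Z^j(v,w)=\langle v,x_j*w\rangle$.

We now compute $Z^j(v,w)$ directly. Let $\mu$ and $\nu$ be the profiles of the connected component which carries the marked point. By rigidification \cite[Lemma 2]{MP}, capping its virtual class with $\mathrm{ev}_1^*[\mathrm{pt}]$ and pushing forward gives the virtual class of rubber maps. Once the relative points are labeled, the latter pushes forward to $\mathrm{DR}_g(0,\mu,-\nu)$.

The Hodge bundle is pulled back from the moduli space of curves. So is $\psi_1$. Indeed, a non-contracted component has special points over both ends of its target component. The only unstable components are therefore rational curves with two special points, and they do not carry the marked point.

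So this connected component contributes the coefficient of $p_\mu p_\nu^\perp$ in \eqref{eq:Hj}. By Lemma \ref{lem:caps}, the remaining components have the same profile $\xi$ at both ends, and they contribute $1/z_\xi$. On the other hand, $p_\nu^\perp(p_{\nu\cup\xi}/z_{\nu\cup\xi})=p_\xi/z_\xi$, so
$$\Big\langle\frac{p_{\mu\cup\xi}}{z_{\mu\cup\xi}},\;p_\mu p_\nu^\perp\,\frac{p_{\nu\cup\xi}}{z_{\nu\cup\xi}}\Big\rangle=\frac1{z_\xi}.$$
Hence $Z^j(v,w)=\langle v,H_jw\rangle$.
\end{proof}

\subsection{Proof of the formula}

\begin{proof}[Proof of Theorem \ref{theo:A}]
By Proposition \ref{prop:Hmult}, every multiplication operator commutes with the $H_j$. By Proposition \ref{prop:RY}, it preserves the line spanned by each $r_\lambda$. For $\lambda\neq\lambda'$ we deduce $r_\lambda*r_{\lambda'}=0$, and so $\langle r_\lambda,r_{\lambda'}\rangle=0$. The components of $\one$ on these lines are the orthogonal idempotents
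$$\varepsilon_\lambda=\frac{\langle\one,r_\lambda\rangle}{\langle r_\lambda,r_\lambda\rangle}\,r_\lambda,
\qquad\text{with}\qquad
\vartheta_\lambda:=\langle\varepsilon_\lambda,\one\rangle=\frac{r_\lambda(1,0,\dots)^2}{\langle r_\lambda,r_\lambda\rangle}.$$
The series $\langle r_\lambda,r_\lambda\rangle$ and $r_\lambda(1,0,\dots)$ are invertible, since their constant terms are $1$ and $\dim\lambda/n!$.

By the gluing formulas, adding a handle amounts to multiplying by $\sum_\lambda\varepsilon_\lambda/\vartheta_\lambda$. So $Z(h|0)(\varepsilon_\lambda)=\vartheta_\lambda^{1-h}$.

Let $W\in\F_n$ be defined by $Z(0|-1)(v)=\langle W,v\rangle$. The gluing formulas give $Z(h|k-1)(v)=Z(h|k)(W*v)$. By Lemma \ref{lem:caps}, we have $W=\sum_\lambda W_\lambda\varepsilon_\lambda$ with
$$W_\lambda=\frac{r_\lambda(1,-u/2,u^2/3,\dots)}{r_\lambda(1,0,0,\dots)}=1+O(u).$$
Hence $Z(h|k)(\varepsilon_\lambda)=\vartheta_\lambda^{1-h}W_\lambda^{-k}$ for all $k\in\ZZ$. Summing over $\lambda$,
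$$[q^n]\exp\mathcal{I}=Z(h|k)(\one)=\sum_{\lambda\vdash n}\vartheta_\lambda^{1-h}W_\lambda^{-k}=Z_n.$$
Thus $\mathcal{I}=F$. The theorem follows from Theorem \ref{theo:corr} and Corollary \ref{coro:inv}.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Concrete computations}

For $n\leqslant 5$ the operator $H_1$ has simple spectrum at $u=0$, so it suffices to determine the $r_\lambda$. Below, $E$ denotes an eigenvalue of $H_1+un/12$ on $\F_n$. We always have $Z_1=1$.

\begin{expl}
For $n=2$ the eigenvectors are $p_1^2+Ep_2$, where $E^2+\frac u2E-1=0$. Setting $x=E^{-2}$, we find
$$Z_2=\sum_{x+1/x\,=\,2+u^2/4}\Big(2+\frac2x\Big)^{h-1}x^k.$$
For $n=3$ the eigenvectors are $p_1^3+Ep_1p_2+\beta p_3$, where
$$E^3+\tfrac52uE^2+(u^2-9)E-6u=0,\qquad \beta=\tfrac13\big(E^2+\tfrac u2E-3\big).$$
This gives
$$Z_3=\sum_E\frac{(6+2E^2+3\beta^2)^{h-1}}{(1-\frac u2E+\frac{u^2}3\beta)^k}.$$
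\end{expl}

\begin{expl}
For $h=0$ and $k=1$, the surface $S$ is the projective plane minus a point. We get
$$Z_2=\frac12+\frac{u^2}8,\qquad Z_3=\frac16+\frac{u^2}8+\frac{u^4}{27}+\frac{u^6}{648}.$$
So $e_{3,1}=1/648$ and $e_{3,0}=1/27$. Their ratio is $24$, which is the weight of the discriminant of plane cubics.
\end{expl}

\begin{expl}
For the Hitchin base of a curve of genus two, $Z_2=8+\frac52u^2+\frac18u^4$ and
$$Z_3=81+\frac{385}{2}u^2+\frac{2243}{24}u^4+\frac{101}{6}u^6+\frac{35}{27}u^8+\frac{7}{162}u^{10}+\frac{1}{1944}u^{12}.$$
Theorem \ref{theo:A} gives the following values of $e_{n,g}$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
g&3&4&5&6&7&8&9&10\\ \hline
n=2&\frac{15}{2}&\frac32&\frac18&&&&&\\
n=3&&\frac{220}{3}&160&\frac{256}{3}&\frac{49}{3}&\frac{35}{27}&\frac{7}{162}&\frac1{1944}
\end{array}
$$
Several entries can be checked directly.
\begin{itemize}[label=-]
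\item The last entry of each row is the inverse of the product of the weights of $A_n$.
\item The first entry is $1/n$ times the number of subgroups of index $n$ in $\pi_1(B)$.
\item The discriminant in $\PP(H^0(K_B^2))$ consists of a conic and six lines. The conic parametrizes reducible curves. Each line contributes $1/4$ to $e_{2,4}=3/2$.
\item For $n=3$, the Hitchin discriminant has weight $6\cdot 26=156$. It contains the caustic, of weight $24$, with multiplicity three \cite{KZ,Ba}. So the nodal locus has weight $84$, and $84/1944=7/162$.
\end{itemize}
\end{expl}

\subsection{Quasi-modularity}

\begin{proof}[Proof of Theorem \ref{theo:C}]
Here $B$ is elliptic and we are in case (P), so $e_{n,g}=I_{n,g}$. The integrand is a polynomial in the Chern characters of $R\pi_*f^*L$, and this polynomial does not depend on $n$. We include the term $n=0$, which only changes the series by a constant.

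We apply the Grothendieck--Riemann--Roch formula of \cite[Appendix 1]{CG}. It writes the product of one Chern character with $[\Mbar_{g,m}(B,n)]^\vir$ as a linear combination of push-forwards of descendant classes. These come from $\Mbar_{g,m}(B,n)$, from $\Mbar_{g,m+1}(B,n)$, and from the boundary spaces, summed over all splittings of $n$. The coefficients do not depend on the degrees. On each of these spaces, $R\pi_*f^*L$ pulls back to the classes of the same kind, corrected by the fiber of $L$ at the node.

By induction on the number of Chern characters, $\sum_{n\geqslant0}I_{n,g}q^n$ is a polynomial in series of the form
$$\sum_{n\geqslant 0}\big\langle\tau_{j_1}(\gamma_1)\cdots\tau_{j_m}(\gamma_m)\big\rangle^B_{g',n}\,q^n,\qquad 2g'-2+m>0,\quad\gamma_i\in H^*(B).$$
All of these are quasi-modular forms, by \cite{OP1,OP2}; see also \cite{ObP}.
\end{proof}

\begin{rem}
For $h=1$, formula \eqref{eq:Z} is a trace over the eigenvectors of the quantum KdV hierarchy. The traces of the Hamiltonians themselves were shown to be quasi-modular by J.-W.~van Ittersum and G.~Ruzza \cite{vIR}.
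\end{rem}

\end{document}
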